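# R-equivalence and zero-cycles on hypersurfaces of large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a local-global principle for R-equivalence on smooth hypersurfaces of degree $d$ over a number field, provided there are at least $(5d)^{4d^4}$ variables. In particular there are only finitely many R-equivalence classes. In larger dimension we determine these classes, and the Chow group of zero-cycles if there is a rational point. The main tool is a circle method for rational curves through two given points, in which the number of variables does not depend on the degree of the curves.

## 1. Introduction

This paper is concerned with the question of when two rational points on a hypersurface can be joined by rational curves defined over the ground field. We show that in large dimension this can be decided in the completions.

We first fix notation. Let $k$ be a number field and $F\in k[x_1,\ldots,x_n]$ a non-singular form of degree $d\geq3$. Let $X\subset\mathbb P^{n-1}_k$ be the hypersurface $F=0$. For a field $L\supset k$, *R-equivalence* is the equivalence relation on $X(L)$ generated by $f(0)\sim f(\infty)$, where $f:\mathbb P^1_L\to X_L$ runs over all morphisms.

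**Theorem 1.1.** *Assume that $n\geq(5d)^{4d^4}$. Then the natural map*
$$X(k)/R\longrightarrow\prod_vX(k_v)/R$$
*is a bijection of finite sets. Two points of $X(k)$ which are R-equivalent over every completion are joined by a chain of at most three rational curves over $k$.*

There can be more than one class, however large $n$ is. Put $Q=x_2^2+\ldots+x_n^2$ and let $F$ be a non-singular rational form close to $(Q-x_1^2)(Q-4x_1^2)$. Then $X(\mathbb R)$ consists of two spheres, and points on different spheres are not R-equivalent.

It is an open problem whether $X(k)/R$ is finite for every smooth projective rationally connected variety over a number field, see Colliot-Thélène's survey [CT11]. Over local fields finiteness is due to Kollár [Kol99]. Over number fields it is known for tori [CTS77], for reductive groups [Gil97], and for Châtelet surfaces and certain intersections of two quadrics [CTSS87]. For smooth cubic hypersurfaces over $\mathbb Q$ of dimension at least $48$, Papanikolopoulos and Siksek [PS17] generate all rational points from a single one by secants and tangents. If $k$ is totally imaginary and $n$ is large enough for Peck's theorem [Pec49] to apply to the polar forms of two points, then these points are joined by two lines. Theorem 1.1 settles the problem for hypersurfaces of any degree over any number field, in the stated range of $n$. We have not tried to optimise this range.

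Next we turn to the group $A_0(X)$ of zero-cycles of degree zero modulo rational equivalence. It is expected to be finite for rationally connected varieties over number fields, and for rational surfaces this is a theorem of Colliot-Thélène [CT83]. For a real place $v$ let $s_v$ be the number of connected components of $X(k_v)$.

**Theorem 1.2.** *There is a number $n_0(d)$, independent of $k$, such that the following holds for $n\geq n_0(d)$.*

i) *The map $X(k)/R\to\prod_{v\ \mathrm{real}}\pi_0(X(k_v))$ is a bijection.*

ii) *If $X(k)\neq\emptyset$, then*
$$A_0(X)\cong\bigoplus_vA_0(X_{k_v})\cong\bigoplus_{v\ \mathrm{real}}(\mathbb Z/2\mathbb Z)^{s_v-1}.$$

The number $n_0(d)$ involves Brauer's theorem on $p$-adic forms, where Wooley's bounds [Woo98] are doubly exponential in $d$. Theorem 1.1 does not use Brauer's theorem.

For the proof of Theorem 1.1 we establish the Hasse principle for rational curves of degree $D$ through two given points. The integer $D$ is dictated by the places of bad reduction, and we have no bound for it. The theorems of Birch [Bir62] and Browning and Heath-Brown [BHB17] need $n$ to grow with $D$. Over finite fields, estimates which are uniform in $D$ go back to Browning and Vishe [BV17]. Over a number field we obtain the uniformity from a covering lemma for Hankel forms. Its proof compares nearby frequencies, in the spirit of Rydin Myerson's repulsion principle [RM18].

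We proceed as follows. Section 2 contains the geometric preliminaries, and in section 3 we deduce Theorem 1.2 from Theorem 1.1. In section 4 we state the result that we need from the circle method. Section 5 contains the covering lemma, which we apply to exponential sums in section 6. We complete the circle method in section 7 and prove Theorem 1.1 in section 8.

We write $e(x)=\exp(2\pi ix)$ and $\|x\|$ for the distance to the nearest integer, and $\mathbb E$ denotes expectation. The ring of integers of $k$ is $\mathfrak o$, and $g=[k:\mathbb Q]$. For $q\in k$ we let $|q|$ be the largest absolute value of a conjugate of $q$.

## 2. Geometric preliminaries

A morphism $f:\mathbb P^1\to X$ is *very free* if $f^*T_X$ is ample. This property is preserved by composition with non-constant maps $\mathbb P^1\to\mathbb P^1$. For $n>d$ the variety $X$ is Fano, hence rationally connected, and we have the following results.

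**Theorem 2.1.** *Let $n>d$.*

i) [Kol96, IV.3.9] *Every finite subset of $X(\bar k)$ lies on a very free curve over $\bar k$.*

ii) [Kol99], [Kol04, Theorem 23] *The R-equivalence classes in $X(k_v)$ are open and finite in number. For real $v$ they are the connected components. Any two R-equivalent points, equal or not, are of the form $f(0),f(\infty)$ for a very free curve $f$ over $k_v$.*

iii) [KS03] *For all but finitely many $v$ the set $X(k_v)/R$ has one element.*

**Lemma 2.2.** *Let a very free curve $f$ of degree $D\geq2$, over a field containing $k$, be given by a vector $\mathbf x(t)$ of polynomials of degree at most $D$. Then $\mathbf y\mapsto\nabla F(\mathbf x)\cdot\mathbf y$ maps the vectors of degree at most $D-2$ onto the polynomials of degree at most $dD-2$.*

*Proof.* Let $\mathcal E\subset\mathcal O(D)^n$ be the sheaf of sections whose values at $0$ and $\infty$ are multiples of those of $\mathbf x$. Multiplication by $\nabla F(\mathbf x)$ maps $\mathcal E$ onto $\mathcal O(dD)(-0-\infty)$. The kernel is an extension of $f^*T_X(-2)$ by $\mathcal O\cdot\mathbf x$, so its first cohomology vanishes. Hence the map is onto on global sections.

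The sections $\mathbf x$ and $t\mathbf x'(t)$ lie in the kernel. After subtracting a combination of them, any section of $\mathcal E$ vanishes at $0$ and $\infty$, and thus has the form $t\mathbf y$. ∎

For a form $G$ of degree at least two let $K(G)$ be the codimension of the affine variety $\nabla G=0$. A lower bound for $K(G)$ is an open condition on $G$. We often use that a closed cone of codimension $c$ meets any linear subspace in codimension at most $c$. In particular $K(G)$ cannot increase on restriction to a subspace.

Write $F(\mathbf a+\mathbf y)=\sum_jF_{\mathbf a,j}(\mathbf y)$, with $F_{\mathbf a,j}$ homogeneous of degree $j$, and put
$$K(F,\mathbf a)=\min_{2\leq j\leq d}K(F_{\mathbf a,j}).$$

**Lemma 2.3.** *For any positive integer $K<n$, the points $\mathbf a\in X$ with $K(F,\mathbf a)\geq K$ form a non-empty open subset.*

*Proof.* The cone of pairs $(\mathbf a,\mathbf y)$ with $\nabla F_{\mathbf a,j}(\mathbf y)=0$ meets the diagonal only in the origin, so it has dimension at most $n$. Hence the vectors $\mathbf a$ whose fibre has dimension greater than $n-K$ form a closed cone of dimension less than $K$. The cone over $X$ has dimension $n-1\geq K$. ∎

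We treat the remaining points by passing to a cover of $X$.

**Lemma 2.4.** *Let $n\geq3$ and let $\mathbf a\in k^n$ be a non-trivial zero of $F$. There is a vector $\Phi$ of $n$ forms of degree $d$ in $n$ variables over $k$, without non-trivial common zero over $\bar k$, such that $\Phi(\mathbf e_1)=\mathbf a$, the form $F\circ\Phi$ is non-singular, and*
$$K(F\circ\Phi,\mathbf e_1)\geq(n-2)/4.$$

*Proof.* The vectors with $\Phi(\mathbf e_1)=\mathbf a$ are
$$\Phi=u_1^d\mathbf a+\sum_{i=1}^du_1^{d-i}\Phi_i(u_2,\ldots,u_n),$$
with $\Phi_i$ homogeneous of degree $i$. They form an affine space, and all our conditions are open. Thus it suffices to satisfy each condition separately over $\bar k$.

If $\mathbf u$ is not a multiple of $\mathbf e_1$, then the Jacobian matrix $A$ of $\Phi$ at $\mathbf u$ can be prescribed freely, and $A\mathbf u=d\Phi(\mathbf u)$. The point $\mathbf u$ is singular for $F\circ\Phi$ exactly if $A^t\nabla F(A\mathbf u)=0$, which is a condition of codimension $n$. Hence a general $F\circ\Phi$ has no such singular point, and in particular $\Phi$ has no zero. The point $\mathbf e_1$ is non-singular once $\nabla F(\mathbf a)\cdot\Phi_1\neq0$.

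The restriction of $(F\circ\Phi)_{\mathbf e_1,j}$ to $u_1=0$ is the part $H_j$ of degree $j$ in $F(\mathbf a+\Phi_1+\ldots+\Phi_d)$. It remains to achieve $K(H_j)\geq(n-2)/4$ for each $2\leq j\leq d^2$. If $j\leq d$, we take $\Phi_j=(u_2^j+\ldots+u_n^j)\mathbf c$ with $\nabla F(\mathbf a)\cdot\mathbf c\neq0$, and all other $\Phi_i$ zero. Then $K(H_j)=n-1$.

Let $j>d$, and write $j=dq+\rho$ with $0\leq\rho<d$. We use only $\Phi_q$ and, if $\rho>0$, also $\Phi_{q+1}$. Multiply them by a parameter $s$. The coefficient of $s^d$ in $H_j$ is then $B(\Phi_q,\Phi_{q+1})$, where $B(\mathbf y,\mathbf z)$ is the part of bidegree $(d-\rho,\rho)$ in $F(\mathbf y+\mathbf z)$. Letting $s$ tend to infinity, we see that it is enough to treat this coefficient.

Restrict $\mathbf y$ and $\mathbf z$ to a subspace of dimension $n'=\lfloor(n-1)/2\rfloor$ on which $F$ is non-singular, and choose coordinates there. Since $B(\mathbf y,\mathbf y)=\binom d\rho F(\mathbf y)$, the variety $\nabla B=0$ in $\mathbb A^{2n'}$ has dimension at most $n'$. Now substitute $q$th powers of $n'$ of the $u_i$ for $\mathbf y$, and $(q+1)$st powers of $n'$ others for $\mathbf z$.

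At a singular point of the resulting form with exactly $c$ vanishing coordinates, $2n'-c$ partial derivatives of $B$ vanish. Such points form a set of dimension at most $\min\{2n'-c,n'+c\}\leq3n'/2$. So the singular locus has codimension at least $n'/2\geq(n-2)/4$. ∎

The last lemma of this section is a multilinear case of the universality of forms of high rank, compare Kazhdan and Ziegler [KZ20].

**Lemma 2.5.** *Let $G$ be a form of degree $j\geq2$ over $k$ with $K(G)\geq r^{j-1}$, and let $\Gamma$ be the $j$-linear form given by its $j$th derivative. For any integers $T_{i_1,\ldots,i_j}$, where $1\leq i_l\leq r$, there are vectors $\mathbf v_{l,i}\in\mathfrak o^n$ and an integer $c\neq0$ with*
$$\Gamma(\mathbf v_{1,i_1},\ldots,\mathbf v_{j,i_j})=cT_{i_1,\ldots,i_j}.$$

*Proof.* It suffices to choose the $\mathbf v_{l,i}$ with $l<j$ such that the $r^{j-1}$ linear forms $\Gamma(\mathbf v_{1,i_1},\ldots,\mathbf v_{j-1,i_{j-1}},\cdot)$ are independent. Then one solves for the $\mathbf v_{j,i}$ and clears denominators.

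Fix a non-trivial linear relation, and an index $(i_1,\ldots,i_{j-1})$ whose coefficient is non-zero. The tuples satisfying the relation form a cone. Intersect it with the subspace on which $\mathbf v_{1,i_1}=\ldots=\mathbf v_{j-1,i_{j-1}}$ and all other vectors vanish. The result is the variety $\nabla G=0$, so the cone has codimension at least $K(G)$. The relations form a projective space of dimension $r^{j-1}-1<K(G)$. Hence a general tuple satisfies none of them. ∎

## 3. Real components and zero-cycles

In this section we deduce Theorem 1.2 from Theorem 1.1. We use the following two results.

**Theorem 3.1** (Skinner [Ski97], see also [FM17]). *Consider $R$ forms of degree $d$ over a number field, and let $V^*$ be the affine variety on which their Jacobian matrix has rank less than $R$. If $V^*$ has codimension greater than $R(R+1)(d-1)2^{d-1}$, then the projective zero set, with $V^*$ removed, satisfies the Hasse principle and weak approximation.*

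**Theorem 3.2** (Brauer [Bra45], Birch [Bir64]). *There is a number $b(d,R)$ such that any $R$ forms of degree at most $d$ in at least $b(d,R)$ variables, over any finite extension of any $\mathbb Q_p$, have a non-trivial common zero.*

We take $n_0(d)=\max\{(5d)^{4d^4},\ b(d,4d)+4d\}$ and assume $n\geq n_0(d)$.

*Proof of Theorem 1.2 i).* Let $v$ be finite or complex, and $\mathbf a,\mathbf b\in X(k_v)$. The forms $F_{\mathbf a,j}$ and $F_{\mathbf b,j}$ with $1\leq j\leq d$ have a non-trivial common zero $\mathbf y$. Each of $\mathbf a,\mathbf b$ is equal to $\mathbf y$ or joined to it by a line on $X$. Thus $X(k_v)/R$ has one element, and the claim follows from Theorem 1.1 and Theorem 2.1 ii). ∎

From now on fix $o\in X(k)$. Let $L/k$ be finite and $w$ a real place of $L$. The *signature* at $w$ of a zero-cycle on $X_L$ counts its real points in each component of $X(L_w)$ modulo two. By [CTI81] it is invariant under rational equivalence. Since $A_0(X_{\mathbb C})=0$, the same work identifies $A_0(X_{L_w})$ with the group of signatures of sum zero.

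A point of $X$ over an étale quadratic $L$-algebra, possibly $L\times L$, defines a zero-cycle of degree two on $X_L$.

**Lemma 3.3.** *Two such cycles with the same signature at every real place of $L$ are rationally equivalent.*

*Proof.* Let the points be $Q_0$ and $Q_\infty$, defined over the algebras $L[\sqrt{\delta_0}]$ and $L[\sqrt{\delta_\infty}]$. For a polynomial $p$ of degree at most four we consider the curve $C:y^2=p(s)$ and the condition
$$F(\mathbf x_0+s\mathbf x_1+s^2\mathbf x_2+y\mathbf x_3)\equiv0\pmod{y^2-p(s)}.\tag{3.1}$$
This is a system of $4d$ forms of degree $d$ in $4n$ variables.

Suppose that $p$ is a separable quartic, and let $h$ be the class of a fibre of $s$. Then the system is the map $H^0(C,2h)^n\to H^0(C,2dh)$ induced by $F$, and a non-zero solution defines a morphism $f:C\to X$. The $d$th powers of sections of $2h$ span $H^0(C,2dh)$. Hence any non-trivial combination of our forms restricts to a non-zero multiple of $F$ on some subspace. It follows that $V^*$ has codimension at least $n-4d+1$, so Theorem 3.1 applies. Moreover, Theorem 3.2 applied to a subspace meeting $V^*$ only in the origin gives non-singular solutions at all finite places. They also exist at complex places.

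Next we construct non-singular solutions at a real place $w$. Two general points of $X(\mathbb C)$ are joined by a chain of two lines, as above, and these lines are free. The chain deforms to smooth conics, so two general points lie on a very free conic, see [Kol96, II.3.11 and II.7.6].

Given components $c_0,c_\infty$ of $X(L_w)$, choose general real points $\mathbf a\in c_0$ and $\mathbf b\in c_\infty$. Write a complex very free conic through them as $\mathbf a+s\mathbf y+s^2\mathbf b$. For $p=-s^2$, the substitution $y=is$ identifies (3.1) with the equation $F(\boldsymbol\xi(s))=0$. Here $\boldsymbol\xi$ and $F(\boldsymbol\xi)$ range over complex polynomials of degree at most $2$ and $2d$ whose first and last coefficients are real. Our conic is a non-singular solution: Lemma 2.2 accounts for the inner coefficients, and moving $\mathbf a$ and $\mathbf b$ accounts for the outer ones.

This solution therefore deforms to a non-singular solution for
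$$p_w=\varepsilon_0-s^2+\varepsilon_\infty s^4,$$
where $\varepsilon_0,\varepsilon_\infty\neq0$ are small and of arbitrary signs. If $\varepsilon_0>0$, then $C$ has a small oval around $s=0$, which is mapped into $c_0$. The same holds at $\infty$.

If the common signature at $w$ is zero, we use this solution. We give $\varepsilon_i$ the sign of $\delta_i$. When this sign is positive, we take for $c_i$ the component containing both real points of $Q_i$.

Otherwise each $Q_i$ has one real point in each of two distinct components $c,c'$. Start from the curve with two ovals constructed above, with the ovals mapping into $c$ and $c'$. Its group of real points is $\mathbb R/\mathbb Z\times\mathbb Z/2\mathbb Z$. So there is a real divisor class $\tau$ of order two with odd degree on both ovals. The real fibres of the pencil $h+\tau$ have one point on each oval, and $2(h+\tau)=2h$. Using this pencil as the coordinate $s$, we obtain a non-singular solution of (3.1) with $p_w$ positive definite. We may assume that it maps $y>0$ into $c$ and $y<0$ into $c'$.

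Now choose $p\in L[s]$ close to every $p_w$, with constant coefficient $\delta_0m_0^2$ and leading coefficient $\delta_\infty m_\infty^2$. Identify the fibres over $0$ and $\infty$ with our two algebras by $y=m_0\sqrt{\delta_0}$ and $y/s^2=m_\infty\sqrt{\delta_\infty}$. At places of non-zero signature we choose the sign of $m_i$ so that $y>0$ corresponds to the real point of $Q_i$ in $c$.

The real solutions persist for $p$, and Theorem 3.1 gives $f:C\to X$ over $L$ close to them. At every real place of the algebra, the image of the fibre over $i$ lies in the same component as $Q_i$. By Theorem 1.2 i) these two points are R-equivalent. The lemma follows, since the two fibres are linearly equivalent on $C$. ∎

*Proof of Theorem 1.2 ii).* For non-real $v$, R-equivalence is trivial over every finite extension of $k_v$, so $A_0(X_{k_v})=0$. By i) every collection of signatures of sum zero comes from $A_0(X)$. It remains to show that a cycle $z$ of degree zero with trivial signatures is zero in $A_0(X)$.

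By i), R-equivalence is trivial over every finite extension of $k(\sqrt{-1})$. Hence $z$ vanishes over this field, and $2z=0$.

Take a Galois extension of $k$ splitting the support of $z$, and let $L$ be the fixed field of a Sylow $2$-subgroup. Since $[L:k]$ is odd, it suffices to show that $z_L=0$. The residue fields of the points of $z_L$ are towers of quadratic extensions of $L$. By i) and Lemma 3.3, the cycle of a point over a quadratic extension is equivalent to a sum of two points over the smaller field. Descending the towers, we find that $z_L$ is a combination of classes $x(P)=[P]-[o]$ with $P\in X(L)$.

For a real place $w$ and a component $c$, let $P_{w,c}\in X(L)$ lie in $c$ at $w$, and in the component of $o$ at the other real places. Lemma 3.3 gives $2x(P)=0$. Applied to one place at a time, it also gives $x(P)=\sum_wx(P_{w,c_w})$, where $c_w$ is the component of $P$ at $w$. By i) we have $x(P_{w,c})=0$ if $o\in c$. Thus the class of $z_L$ is a linear function of its signatures, and so it vanishes. ∎

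## 4. Statement of the circle method result

We may assume that $F$ has coefficients in $\mathfrak o$. Let $\mathbf a,\mathbf b\in\mathfrak o^n$ be non-trivial zeros of $F$, and let $D>d$. Put
$$\mathbf x(t)=\lambda\mathbf a+t\mathbf y(t)+\mu t^D\mathbf b,\qquad \mathbf y(t)=\mathbf x_1+\mathbf x_2t+\ldots+\mathbf x_{D-1}t^{D-2}.$$
The coefficients of $1$ and $t^{dD}$ in $F(\mathbf x(t))$ vanish. For $0<j<d$ the coefficient of $t^j$ is divisible by $\lambda^{d-j}$, and that of $t^{dD-j}$ by $\mu^{d-j}$.

For $0<i<dD$ let $G_i$ be the coefficient of $t^i$ with these factors removed. It is a form in $\mathbf u=(\lambda,\mu,\mathbf y)$ of degree $d_i=\min\{i,d,dD-i\}$. Let $W_D$ be the affine variety given by the $G_i$. We call a point of $W_D$ non-singular if the Jacobian matrix of the $G_i$ has full rank there.

**Theorem 4.1.** *Assume that $K(F,\mathbf a)$ and $K(F,\mathbf b)$ are at least $(16d)^{2d^2}$. Then $W_D$ is geometrically irreducible for every $D>d$. If $W_D$ has a non-singular point over every completion of $k$, then $W_D(k)$ is Zariski-dense.*

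The proof occupies the next three sections. We put $E=D-2$ and
$$m=128d^2,\qquad r=2^{d+1}m^{d-1}.$$
Then $r^{d-1}\leq(16d)^{2d^2}$, so Lemma 2.5 applies to $F_{\mathbf a,j}$ and $F_{\mathbf b,j}$ for $2\leq j\leq d$. Throughout, $P$ is a large integer. Implied constants may depend on $k,F,\mathbf a,\mathbf b,D,\varepsilon$ and on fixed weights.

## 5. Hankel forms

Let $\mathcal P_j$ be the group of polynomials in $\mathfrak o[t]$ of degree at most $jE$. It has rank $N_j=g(jE+1)$. We use the basis $\omega t^i$, where $\omega$ runs through a fixed integral basis of $\mathfrak o$. Let $\mathcal B_j\subset\mathcal P_j$ be the box in which all coordinates are at most $P^j$ in absolute value. We give the torus $\mathbb T_j=\operatorname{Hom}(\mathcal P_j,\mathbb R/\mathbb Z)$ the maximum metric.

For $\alpha\in\mathbb T_{j+1}$ let $\sigma_j(\alpha)$ be the proportion of $z\in\mathcal B_j$ such that
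$$\|\alpha(zw)\|\leq P^{-1}\quad\text{for all basis elements }w\text{ of }\mathcal P_1.\tag{5.1}$$

**Lemma 5.1.** *For $0<\delta\leq1$, the set of $\alpha\in\mathbb T_2$ with $\sigma_1(\alpha)\geq\delta$ is a union of $O(\delta^{-128}P^\varepsilon)$ sets of diameter at most $P^{-2}$.*

The important point is that the exponent $128$ depends neither on $E$ nor on $k$.

*Proof.* Write $N=N_1$. We identify $\beta\in\operatorname{Hom}(\mathcal P_2,\mathbb R)$ with the symmetric matrix $(\beta(ww'))$. Let $s_1(\beta)\geq s_2(\beta)\geq\ldots$ be its singular values, continued by zeros.

Over $\mathbb C$ this bilinear form is a direct sum of $g$ Hankel forms. The Hankel matrices of rank at most $c$ form the cone over a secant variety of a rational normal curve, of dimension at most $2c$, see [Har92, Proposition 9.7]. So the $\beta$ of rank at most $4c$ lie in a complex cone of dimension at most $8c$. Choose a linear map $\pi_c$ to $\mathbb R^{8c}$ whose kernel meets this cone trivially. By compactness we have
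$$|\beta|\ll|\pi_c(\beta)|+s_{4c+1}(\beta),\qquad0\leq c\leq N.\tag{5.2}$$

Now let $\sigma_1(\alpha)\geq\delta$, and let $M$ be a bounded real symmetric lift of $(\alpha(ww'))$. Consider the lattice of vectors
$$\big(P^{-1}z,\ P(Mz-z')\big),\qquad z,z'\in\mathbb Z^N.$$
As in the proof of [Dav05, Lemma 12.6], its successive minima satisfy $\lambda_i\lambda_{2N+1-i}\asymp1$. Hence the unit cube contains $\ll(\lambda_1\cdots\lambda_N)^{-1}$ lattice points.

Let $T_1\geq\ldots\geq T_N\geq1$ be the numbers $P\lambda_N,\ldots,P\lambda_1$. Then $\prod T_i\ll\delta^{-1}$, and there are independent integer vectors $(z_i,z_i')$ with
$$|z_i|\leq T_i,\qquad|Mz_i-z_i'|\leq T_iP^{-2}.\tag{5.3}$$
The exterior product of the vectors $(z_i,Mz_i-z_i')$ has length $\gg1$. Thus the matrix $A_0$ with columns $z_i/T_i$ satisfies
$$\prod_{i\leq N}\big(s_i(A_0)+P^{-2}\big)\gg\delta.$$
Raising its small singular values to $P^{-2}$, we obtain a bounded matrix $A=A_0+O(P^{-2})$ with $|\det A|\gg\delta$.

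Let $L_i$ be the least power of two which is at least $T_i$ and $s_i(A^{-1})$, and put $L_{N+1}=1$. The sequence $L_i$ is non-increasing, and
$$\Pi:=L_1\cdots L_N\ll\delta^{-2}.$$
Since $L_1\ll P^2$, only $O(P^\varepsilon)$ sequences occur. We fix one of them and let $\mathcal A$ be the corresponding set of $\alpha$.

Let $0\leq c\leq N$ and let $\eta>0$ be a small constant. Suppose that $\alpha,\tilde\alpha\in\mathcal A$ differ by a real $\beta$ with $|\beta|\leq\eta L_{c+1}^{-2}$. We mark the data of $\tilde\alpha$ by a tilde. For $i,j>c$ we have $|\beta(z_i\tilde z_j)|<1/2$. By (5.3), both $\alpha(z_i\tilde z_j)$ and $\tilde\alpha(z_i\tilde z_j)$ are $O(T_i\tilde T_jP^{-2})$ modulo one. Therefore
$$\beta(z_i\tilde z_j)\ll T_i\tilde T_jP^{-2},\qquad i,j>c.$$
So $A^t\beta\tilde A$ is $O(P^{-2})$ up to a matrix of rank at most $2c$. Each of $A^{-1}$ and $\tilde A^{-1}$ is $O(L_{c+1})$ up to a matrix of rank at most $c$. Hence $s_{4c+1}(\beta)\ll L_{c+1}^2P^{-2}$, and (5.2) gives
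$$|\beta|\ll|\pi_c(\beta)|+L_{c+1}^2P^{-2}.$$
Subdividing according to the value of $\pi_c$, we obtain the following statement.

$(*)_c$ A subset of $\mathcal A$ of diameter at most $\min\{\rho,\eta L_{c+1}^{-2}\}$ splits into $O(1+(\rho/\rho')^{8c})$ sets of diameter at most $\rho'$, provided that $\rho'\gg L_{c+1}^2P^{-2}$.

Let $c_0\geq0$ be minimal with $L_{c_0+1}\leq P^{1/2}$. Then $P^{c_0}\leq\Pi^2$. We start from $O(1)$ sets of diameter at most $\eta$ and subdivide them in three stages.

First, for $c=N,\ldots,c_0+1$, we use $(*)_c$ to pass from diameter $\eta L_{c+1}^{-2}$ to $\eta L_c^{-2}$. Next we use $(*)_{c_0}$ to reach diameter $L_{c_0+1}^2P^{-2}$. Finally, for $c=c_0+1,\ldots,N$, we use $(*)_c$ to pass from $L_c^2P^{-2}$ to $L_{c+1}^2P^{-2}$. The number of sets of diameter at most $P^{-2}$ obtained in this way is
$$\ll P^{16c_0}\prod_{c=1}^N(L_c/L_{c+1})^{32c}\leq\Pi^{64}\ll\delta^{-128}.\qquad∎$$

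We will use the following observation. Fix a constant $C$ and a cube of side $C/P$ in $(\mathbb R/\mathbb Z)^{N_1}$. Then
$$\#\{z\in\mathcal P_j:\ |z|\leq CP^j,\ (\alpha(zw))_w\text{ lies in the cube}\}\ll\sigma_j(\alpha)\,\#\mathcal B_j.\tag{5.4}$$
To see this, cut the box and the cube into $O(1)$ small pieces and take differences within a piece.

**Lemma 5.2.** *For $1\leq j<d$ one has*
$$\int_{\mathbb T_{j+1}}\sigma_j(\alpha)^m\,d\alpha\ll P^{-(j+1)N_{j+1}+\varepsilon}.$$

*Proof.* For $0\leq a,l<j$ define $\alpha_{a,l}\in\mathbb T_2$ by $\alpha_{a,l}(z)=\alpha(t^{aE}P^lz)$. For any $z_0$, the number of $z\in\mathcal B_1$ such that $z_0+t^{aE}P^lz$ satisfies (5.1) is $O(\sigma_1(\alpha_{a,l})\#\mathcal B_1)$, by (5.4). Summing over the $z_0$ with coordinates at most $2P^j$ gives
$$\sigma_j(\alpha)\ll\sigma_1(\alpha_{a,l}).$$
If $\|P^l\theta\|\leq P^{-2}$ for $0\leq l<j$, then $\|\theta\|\leq P^{-j-1}$. Hence, if all $\alpha_{a,l}$ are known up to $P^{-2}$, then $\alpha$ is known up to $P^{-j-1}$. Lemma 5.1 now yields
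$$\operatorname{meas}\{\sigma_j\geq\delta\}\ll\delta^{-128j^2}P^{-(j+1)N_{j+1}+\varepsilon}.$$
The lemma follows since $m>128j^2$. ∎

Let $u$ be the difference of two independent uniformly distributed elements of $\mathcal B_1$. We define random elements $Z_j\in\mathcal P_j$ by
$$Z_1=u,\qquad Z_{j+1}=\sum_{\nu=1}^mu^{(\nu)}Z_j^{(\nu)},$$
where the $u^{(\nu)}$ and $Z_j^{(\nu)}$ are independent copies of $u$ and $Z_j$. Put $\phi_j(\alpha)=\mathbb E\,e(\alpha(Z_j))$.

**Lemma 5.3.** *For $1\leq j\leq d$ one has $\phi_j\geq0$ and $\int_{\mathbb T_j}\phi_j\ll P^{-jN_j+\varepsilon}$.*

*Proof.* This is clear for $j=1$. Assume it for some $j<d$. By Fourier inversion, $Z_j$ takes each value with probability $O(P^\varepsilon/\#\mathcal B_j)$. Moreover $Z_j\ll P^j$. For fixed $z$ we have
$$0\leq\mathbb E\,e(\alpha(uz))\ll\prod_w\min\{1,(P\|\alpha(zw)\|)^{-2}\}.$$
Summing over cubes of side $1/P$ and using (5.4), we get $0\leq\phi_{j+1}\ll P^\varepsilon\sigma_j^m$. Now apply Lemma 5.2. ∎

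## 6. Exponential sums

We view $\mathbf u=(\lambda,\mu,\mathbf y)$ as a vector of $n^*$ rational integers. Fix a smooth compactly supported weight $\psi\geq0$ on $\mathbb R^{n^*}$ with positive integral. For $\boldsymbol\alpha=(\alpha_i)_{0<i<dD}$ with $\alpha_i\in\operatorname{Hom}(\mathfrak o,\mathbb R/\mathbb Z)$ we put
$$S(\boldsymbol\alpha)=P^{-n^*}\sum_{\mathbf u}\psi(\mathbf u/P)\,e\Big(\sum_i\alpha_i(G_i(\mathbf u))\Big).$$
The frequencies with $d_i=d$ define an element $\alpha^\flat\in\mathbb T_d$ by $\alpha^\flat(\sum z_it^i)=\sum\alpha_{i+d}(z_i)$. The part of the phase of degree $d$ in $\mathbf y$ is $\alpha^\flat(F(\mathbf y))$. We use Weyl differencing in the following form.

**Lemma 6.1.** *Let $j\geq2$, and let $f:\mathbb Z^N\to\mathbb R/\mathbb Z$ be a polynomial of degree at most $j$, with $j$-linear $j$th difference $\Delta f$. Let $h_1,\ldots,h_j$ be independent random vectors of size $O(Z)$, and let $h_l'$ be independent copies of them. If $W$ is smooth and its derivatives of each order are $O(1)$ on bounded sets, then*
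$$\Big|\mathbb E\,W\Big(Z^{-1}\sum h_l\Big)e\Big(f\Big(\sum h_l\Big)\Big)\Big|^{2^j}\ll\mathbb E\,e\big(\Delta f(h_1-h_1',\ldots,h_j-h_j')\big).$$

*Proof.* Multiply $W$ by a smooth cut-off and apply Fourier inversion. This replaces $W$ by a linear phase, which does not alter $\Delta f$. Then apply the Cauchy–Schwarz inequality once in each $h_l$. ∎

We apply the lemma after replacing $\mathbf u$ by a random translate in the definition of $S$. If the shift is $O(P)$, then only $O(P^{n^*})$ base points $\mathbf u$ contribute.

**Lemma 6.2.** *There is an integer $c\neq0$, independent of $P$ and $\boldsymbol\alpha$, such that $S(\boldsymbol\alpha)\ll\phi_d(c\alpha^\flat)^2$.*

*Proof.* The sum of $2^{d+1}$ independent copies of $Z_d$ is a $d$-linear form with integer coefficients in $d$ groups of independent copies of $u$. Each group has at most $r$ members. Apply Lemma 2.5 to $F$ and these coefficients.

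Shift $\mathbf y$ by $h_1+\ldots+h_d$, where $h_l=\sum_iu_{l,i}\mathbf v_{l,i}$ and the $u_{l,i}$ are independent and uniform in $\mathcal B_1$. Lemma 6.1 gives $|S(\boldsymbol\alpha)|^{2^d}\ll\phi_d(c\alpha^\flat)^{2^{d+1}}$. ∎

It remains to control the $2d-2$ frequencies with $d_i<d$. We descend through the degrees as in [BHB17]. In place of the shrinking lemma we use dilated shifts, a device which is also used by Diao and Wurzinger [DW26].

**Lemma 6.3.** *Let $H$ exceed a suitable constant, and assume that $Y=H^{4d^{d+3}}\leq P$. If $|S(\boldsymbol\alpha)|\geq H^{-gm^{d-1}}$, then there is a non-zero $q\in\mathfrak o$ with*
$$|q|\leq Y,\qquad\|\alpha_i(q\omega)\|\leq YP^{-d_i}\tag{6.1}$$
*for all $i$ and all basis elements $\omega$.*

*Proof.* We begin with the frequencies of degree $d$. Put $Z=P$ and $M=\lfloor ZH^{-d^3}\rfloor$. Apply Lemma 2.5 to $F$ and the diagonal array $T$, whose entries are $1$ if all indices agree and $0$ otherwise.

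For $0\leq a,b<d$ write $\gamma=t^{aE}M^b$ as a product $\gamma_1\cdots\gamma_{d-1}$ with $\gamma_l\in\{1,M,t^E,t^EM\}$. We shift $\mathbf y$ by the sum of the vectors
$$h_l=\gamma_l\sum_{i\leq r}u_{l,i}\mathbf v_{l,i}\quad(l<d),\qquad h_d=\sum_{i\leq r}u_{d,i}\mathbf v_{d,i}.$$
Here all $u_{l,i}$ are independent. For $l<d$ they are uniform among the elements of $\mathfrak o$ with coordinates at most $H$. The $u_{d,i}\in\mathcal P_1$ are distributed according to a smooth bump function at scale $Z$.

Lemma 6.1 gives $|S(\boldsymbol\alpha)|^{2^d}\ll\rho^r$, where
$$\rho=\mathbb E_{u_1,\ldots,u_{d-1}}\big|\mathbb E_{u_d}\,e\big(\alpha^\flat(c\gamma u_1\cdots u_d)\big)\big|^2.$$
In this formula $u_d$ is a copy of $u_{d,1}$, and for $l<d$ the variable $u_l$ is the difference of two copies of $u_{l,1}$. Our hypothesis implies $\rho\gg H^{-g/2}$.

The product $u_1\cdots u_{d-1}$ vanishes with probability $O(H^{-g})$. By Poisson summation the inner mean is $O(H^{-g})$, unless all coefficients of its linear phase are within $H/Z$ of an integer. Hence there is a non-zero $q_\gamma\in\mathfrak o$ with $q_\gamma\ll H^{d-1}$ and
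$$\|\alpha^\flat(\gamma q_\gamma w)\|\leq H/Z$$
for all basis elements $w$ of $\mathcal P_1$.

Let $q$ be the product of the $d^2$ numbers $q_\gamma$. For large $H$ we obtain
$$\|M^b\alpha^\flat(t^{aE}qw)\|\leq H^{d^3-1}/Z<1/(2M),\qquad0\leq b<d.$$
These inequalities imply $\|\alpha^\flat(t^{aE}qw)\|<M^{-d}\ll H^{d^4}Z^{-d}$. The elements $t^{aE}w$ include a basis of $\mathcal P_d$. So (6.1) holds for $d_i=d$, with $H^{2d^4}$ in place of $Y$.

Now let $1\leq j<d$. Assume that (6.1) holds for all $i$ with $d_i>j$, with some $Y'$ in place of $Y$. We claim that it holds for $d_i\geq j$ with $Y'^dH^{2d^4}$ in place of $Y$, for a new $q$. This proves the lemma, since
$$2d^4(1+d+\ldots+d^{d-1})\leq4d^{d+3}.$$
The same inequality shows that $Z=P/Y'$ is at least $H^{d^3}$ at every step.

We shift $\mathbf x_1$ by $qh$, where $h\in\mathfrak o^n$ and $h\ll Z$. If $d_i>j$, then $G_i$ changes by $q$ times a polynomial in $h$ over $\mathfrak o$. As a polynomial in $h/Z$, the latter has coefficients $O(ZP^{d_i-1})$. By our assumption, the change in $\alpha_i(G_i)$ is congruent modulo one to a real polynomial in $h/Z$ with bounded coefficients. We absorb it into the weight $W$.

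The form $G_{dD-j}$ does not contain $\mathbf x_1$, because $D>d$. So the remaining phase has degree at most $j$ in $h$, and its part of degree $j$ is $\alpha_j(q^jF_{\mathbf a,j}(h))$.

If $j\geq2$, we repeat the first part of the proof with $F_{\mathbf a,j}$ and the present $Z$. There are now $j$ shifts, the last one is taken over $\mathfrak o$, and $\gamma=M^b$ for $0\leq b<j$. This produces a non-zero $q_1\in\mathfrak o$ with $q_1\ll H^{d^2}$ and
$$\|\alpha_j(q^jq_1\omega)\|\ll H^{d^4}Z^{-j}.$$
If $j=1$, then a single smoothly distributed shift and Poisson summation give the same conclusion, with $q_1$ a non-zero coordinate of $\nabla F(\mathbf a)$.

Shifting $\mathbf x_{D-1}$ instead gives a corresponding $q_2$ for $\alpha_{dD-j}$. The element $q^jq_1q_2$ satisfies the claim. ∎

## 7. Circle method

Put $\Delta=g\sum_id_i=dN_d+gd(d-1)$.

**Lemma 7.1.** *For $0<\delta\leq1$ one has*
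$$\operatorname{meas}\{\boldsymbol\alpha:|S(\boldsymbol\alpha)|\geq\delta\}\ll\delta^{-3/4}P^{-\Delta+\varepsilon}.$$

*Proof.* By Lemma 6.2 and Lemma 5.3, the component $\alpha^\flat$ lies in a set of measure $O(\delta^{-1/2}P^{-dN_d+\varepsilon})$.

Let $H$ be a large constant multiple of $\delta^{-1/(gm^{d-1})}$, and define $Y$ as in Lemma 6.3. For $d\geq3$ we have $m^{d-1}\geq16d^{d+5}$, and hence $Y^{gd^2}\ll\delta^{-1/4}$.

If $Y\leq P$, then the remaining $2d-2$ frequencies satisfy (6.1) for one of $O(Y^g)$ values of $q$. Since multiplication by $q$ preserves Haar measure, they lie in a set of measure
$$\ll Y^{(2d-1)g}P^{-gd(d-1)}\leq Y^{gd^2}P^{-gd(d-1)}.$$
If $Y>P$, the last expression exceeds one, so it is again an upper bound for the measure. Multiplying the two bounds proves the lemma. ∎

Let $\varrho=g(dD-1)$ be the number of real coordinates of $\boldsymbol\alpha$. The major arcs $\mathfrak M(Q)$ consist of the points with
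$$\alpha_i=a_i/q+P^{-d_i}\gamma_i,$$
where $q\leq Q$ is a positive integer, $a\in(\mathbb Z/q\mathbb Z)^\varrho$ is primitive, and $\gamma\in\mathbb R^\varrho$ satisfies $|\gamma|\leq Q$.

In Lemma 6.3 we may replace $q$ by its absolute norm, at the cost of replacing $Y$ by $O(Y^g)$. Hence there is some $\kappa>0$ such that $S(\boldsymbol\alpha)\ll Q^{-4\kappa}$ outside $\mathfrak M(Q)$, for $1\leq Q\leq P$. Integrating Lemma 7.1 over $\delta$ gives
$$\int_{\boldsymbol\alpha\notin\mathfrak M(Q)}|S(\boldsymbol\alpha)|\,d\boldsymbol\alpha\ll Q^{-\kappa}P^{-\Delta+\varepsilon}.\tag{7.1}$$

*Proof of Theorem 4.1.* Write the $G_i$ as a vector $\mathbf G$ of $\varrho$ forms over $\mathbb Z$, and put
$$S_{a,q}=q^{-n^*}\sum_{\mathbf u\bmod q}e(a\cdot\mathbf G(\mathbf u)/q),\qquad I(\gamma)=\int\psi(\mathbf u)\,e(\gamma\cdot\mathbf G(\mathbf u))\,d\mathbf u.$$
Let $Q$ be a large integer and $P=Q^{2\varrho+4}$. The arcs in $\mathfrak M(2Q)$ are disjoint and have total measure $O(Q^{2\varrho+1}P^{-\Delta})$. Splitting $\mathbf u$ into residue classes, we find on them
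$$S(\boldsymbol\alpha)=S_{a,q}I(\gamma)+O(Q^2/P).$$
We integrate over $\mathfrak M(2Q)\setminus\mathfrak M(Q)$ and use (7.1). This gives
$$\sum_{q,a}\ \int_{Q<\max\{q,|\gamma|\}\leq2Q}|S_{a,q}I(\gamma)|\,d\gamma\ll Q^{-\kappa/2}+Q^{-1}.$$
By dyadic summation, $\mathfrak S=\sum_{q,a}S_{a,q}$ and $J=\int I(\gamma)\,d\gamma$ converge absolutely. Using (7.1) once more, we obtain for these values of $P$ the formula
$$\sum_{\mathbf G(\mathbf u)=0}\psi(\mathbf u/P)=(\mathfrak SJ+o(1))P^{n^*-\Delta}.\tag{7.2}$$

We first deduce irreducibility. Every geometric component of $W_D$ has dimension at least $\nu=(n^*-\varrho)/g$. Absolute convergence implies that $\sum_a|S_{a,p}|\to0$ as the prime $p$ tends to infinity. Detecting the equations modulo a prime ideal $\mathfrak p\mid p$ by characters, we get
$$\#W_D(\mathfrak o/\mathfrak p)=(1+o(1))(N\mathfrak p)^\nu.$$
Our hypotheses are unchanged by finite extensions of $k$. So this estimate also holds over a field over which all geometric components are defined. By the Lang–Weil estimate there is only one component.

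Now assume that there are non-singular points over all completions. By homogeneity we may take them integral at the finite places. The series $\mathfrak S$ is an absolutely convergent product of local densities, and these are positive by Hensel's lemma. Thus $\mathfrak S>0$.

Let $V\subset W_D$ be a proper closed subset. Since $W_D$ is geometrically irreducible, we can move the archimedean points off $V$. They give a non-singular real zero of $\mathbf G$. Choose $\psi$ positive at this zero and supported in a small neighbourhood of it which avoids $V$. Then $I$ is the Fourier transform of a smooth compactly supported density which is positive at the origin, so $J>0$. Now (7.2) gives a point of $W_D(k)$ outside $V$. ∎

## 8. Proof of Theorem 1.1

We first treat points which satisfy the hypothesis of Theorem 4.1.

**Proposition 8.1.** *Let $\mathbf a,\mathbf b\in X(k)$ be R-equivalent over every completion, with*
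$$K(F,\mathbf a),\ K(F,\mathbf b)\geq(16d)^{2d^2}.$$
*Let $U\subset X$ be open and non-empty. Then there is a very free curve $f$ over $k$ which meets $U$ and satisfies $f(0)=\mathbf a$ and $f(\infty)=\mathbf b$.*

*Proof.* Let $M_D\subset W_D$ be the open subset on which $\lambda\mu\neq0$, the entries of $\mathbf x(t)$ are coprime, and the resulting curve is very free. By Lemma 2.2 all points of $M_D$ are non-singular. The substitution $t\mapsto t^l$ maps $M_D$ into $M_{lD}$.

By Theorem 2.1 i) and a reparametrisation, there is some $D_0>d$ such that $M_{D_0}(\bar k)$ contains a curve meeting $U$. By Theorem 4.1 the smooth variety $M_{D_0}$ is geometrically irreducible. The Lang–Weil estimate and Hensel's lemma show that $M_{D_0}(k_v)\neq\emptyset$ for all $v$ outside a finite set $\Sigma$.

For each $v\in\Sigma$, Theorem 2.1 ii) provides a very free curve over $k_v$ from $\mathbf a$ to $\mathbf b$, of some degree $D_v$. Let $D$ be a common multiple of $D_0$ and all the $D_v$. Then $M_D(k_v)\neq\emptyset$ for every $v$, so $W_D(k)$ is Zariski-dense by Theorem 4.1. The curves in $M_D$ which meet $U$ form a non-empty open subset, and hence one of them is defined over $k$. ∎

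*Proof of Theorem 1.1.* By Theorem 2.1 the product $\prod_vX(k_v)/R$ is finite, almost all of its factors are trivial, and all classes are open. The map is therefore surjective by Theorem 3.1 with $R=1$.

Let $U\subset X$ be the set of $\mathbf a$ with $K(F,\mathbf a)\geq(16d)^{2d^2}$. It is open and non-empty by Lemma 2.3. We claim that every $\mathbf a\in X(k)$ is joined to a point of $U(k)$ by a rational curve over $k$.

Take $\Phi$ as in Lemma 2.4. The smooth hypersurface $X':F\circ\Phi=0$ has degree $d^2$, and $\Phi:X'\to X$ is a finite surjective morphism. Our assumption on $n$ gives
$$K(F\circ\Phi,\mathbf e_1)\geq(n-2)/4\geq(4d)^{4d^4}=(16d^2)^{2d^4}.$$
Hence Proposition 8.1 applies to $X'$, with both points equal to $\mathbf e_1$ and with the open set $\Phi^{-1}(U)$. The image under $\Phi$ of the resulting curve passes through $\mathbf a$, and it maps all but finitely many rational parameters into $U$. This proves the claim.

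Finally, let $\mathbf a,\mathbf b\in X(k)$ be R-equivalent over every completion. Join them to points $\mathbf a',\mathbf b'\in U(k)$. These are again R-equivalent over every completion, so by Proposition 8.1 they are joined by a rational curve over $k$. This gives the required chain of three curves, and shows that the map is injective. ∎
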